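\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\na}{\nabla}
\newcommand{\pd}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Ideal flow around a thin obstacle]{Two Dimensional Ideal Flow Around a Thin Obstacle Need Not Have a Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $k$ we construct an arbitrarily small $C^k$ vorticity, compactly supported away from a segment, such that the classical solutions of the Euler equations outside the confocal ellipses shrinking to the segment do not converge. They have a continuum of limit points. Thus the subsequence in Lacave's thin obstacle theorem cannot be removed, and Yudovich's uniqueness theorem fails outside a flat plate, with no external force and for data of any finite smoothness.
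\end{abstract}

\maketitle

\section{Introduction}

This article asks whether a two-dimensional incompressible ideal flow has a limit when the obstacle is flattened onto a curve. We take the simplest geometry. The curve is the plate $\Gamma=[0,1]\subset\C=\R^2$, its exterior is $\Pi$, and the obstacles are the confocal ellipses
$$\Omega_\e=\Bigl\{\frac{(T+1)^2}{4T}:\ 1\le |T|<1+\e\Bigr\},\qquad \Pi_\e=\R^2\setminus\overline{\Omega_\e}.$$
Let $\om_0\in C^1_c(\Pi)$ be independent of $\e$. For small $\e$, Kikuchi \cite{Ki} gives a unique global classical solution of
\begin{equation}\label{euler}
\pd_t\om^\e+u^\e\cdot\na\om^\e=0,\quad \operatorname{div}u^\e=0,\quad\operatorname{curl}u^\e=\om^\e\quad\text{in }\Pi_\e,
\end{equation}
with initial vorticity $\om_0$, where $u^\e$ is tangent to the boundary, vanishes at infinity and has zero circulation around $\Omega_\e$. We extend $u^\e$ and $\om^\e$ by zero.

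Obstacles shrinking to a point were studied by Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILL}, and obstacles shrinking to a curve by Lacave \cite{La}, where the ellipses are Example 3.3. By Theorem 1.1 and Proposition 5.2 of \cite{La}, whose estimates use only that $\om_0$ is bounded and compactly supported, every sequence $\e\to0$ has a subsequence along which $u^\e\to u$ in $L^2_{\rm loc}(\R_+\times\R^2)$ and $\om^\e(t)\rightharpoonup\om(t)$ for every $t$. The limit is a weak solution of the Euler equations in $\Pi$, and its vorticity is bounded and weakly continuous in time. Existence was extended to very general domains in \cite{GL}.

The whole family would converge if Yudovich's uniqueness theorem \cite{Yu} held in $\Pi$. That theorem is known for domains with acute corners \cite{LMW,DT}, and for a class containing the $C^{1,s}$ domains with $s>1/2$ \cite{AN}. On more singular domains, the main results require that the vorticity remain constant near the boundary \cite{La2,LZ,HZ}. Outside a curve, this is obtained in \cite{La2} from sign conditions on the vorticity and the circulation. Uniqueness on singular domains is described in \cite{AN} as a major open problem, which smoothness of the data does not simplify, because vorticity can lose continuity \cite{KZ}. We show that both uniqueness and convergence fail.

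\begin{theorem}\label{main}
For every integer $k\ge1$ there exist $\om_0\in C^k_c(\Pi)$, with $\int\om_0=0$ and arbitrarily small $C^k$ norm, and $\varphi\in C_c(\R^2)$, such that:
\begin{itemize}
\item[(a)] the solutions of \eqref{euler} satisfy
$$\liminf_{\e\to0}\int\om^\e(1)\,\varphi<\limsup_{\e\to0}\int\om^\e(1)\,\varphi;$$
\item[(b)] each number between these two values equals $\int\om(1)\varphi$ for some global weak solution $(u,\om)$ in $\Pi$, which is the limit of $(u^\e,\om^\e)$ along a sequence $\e\to0$.
\end{itemize}
In particular, the unforced Euler equations in $\Pi$ have a continuum of solutions with finite energy, bounded vorticity and the same initial velocity.
\end{theorem}

The datum is very special and depends on $k$. We do not know whether it can be taken in $C^\infty$.

In the whole plane, non-uniqueness with unbounded vorticity in $L^p$ was proved by Vishik \cite{Vi} with a force, and recently without a force in \cite{Ch,Co,HQSZ}. We know of no published example with bounded vorticity and finite energy. The closest scheme to ours is that of Choi \cite{Ch}, in which a sequence of unstable quadrupoles is tuned by a topological argument and each scale sets off the next. There, the fast time scales come from large vorticity. Here the vorticity is small and smooth, and they come from the two endpoints of $\Gamma$.

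The mechanism is as follows. Near the endpoint $0$ the stream function is a combination of $\Im z^{1/2}$, $\Im z$ and $\Im z^{3/2}$, up to a regular remainder. We make the three coefficients vanish to high order at one time. Thin strips of vorticity, which we call \emph{tapes}, then drift past the other endpoint and impose a prescribed oscillation on the first coefficient. The oscillation is tiny, but close enough to $0$ it stirs the fluid strongly. During a sequence of short time windows, the stirring mixes a small \emph{packet} of vorticity and then unmixes it. An extremely small change of velocity, applied while the packet is mixed, spoils the unmixing. This changes the velocity which the packet induces, by enough to spoil the unmixing of the next and larger packet. The thickness of the ellipse starts this chain at a stage which depends on $\e$.

We borrow three further ideas. The stirring is built by Lie saturation \cite{Ju}. The mixing estimate uses random phases and the two-point motion, as in \cite{BCG}. Mixing followed by unmixing was used in \cite{HT} to show that vanishing viscosity does not select a solution of a linear transport equation.

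Section 2 collects properties of the Biot--Savart law, and Section 3 treats two model flows. In Section 4 we define a family of flows outside the plate. Section 5 contains the {\it a priori} estimates and the choice of $\om_0$. In Section 6 we compare with the flows outside the ellipses and prove the theorem. A list of notations closes the paper.

\section{The Laplacian outside a thin ellipse}

\subsection{Conformal maps}
With the principal square root, let
$$\zeta=i(1-1/z)^{-1/2},\qquad T=\frac{\zeta+i}{\zeta-i}.$$
Then $\zeta$ maps $\Pi\cup\{\infty\}$ onto the upper half-plane, $z=(T+1)^2/(4T)$, and $\Pi_\e=\{|T|>1+\e\}$. Near $0$ we also use $w=\sqrt z$ with $\Im w>0$, so that $\zeta=w+O(w^3)$. We put
$$d(z)=\min(1,\operatorname{dist}(z,\Gamma)),\qquad r(z)=\min(1,|z|,|z-1|).$$
A stream function $\Psi$ generates the velocity $(\pd_2\Psi,-\pd_1\Psi)$. If $\Psi=\Im F(w)$ with $F$ holomorphic, the trajectories solve $4|w|^2\dot w=\overline{F'(w)}$.

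\subsection{The Biot--Savart law}
For $\e\ge0$, and with $T'=T(z')$, the positive Green function of $\Pi_\e$ is
$$G_\e(z,z')=\frac1{2\pi}\log\frac{|T\overline{T'}-(1+\e)^2|}{(1+\e)|T-T'|}.$$
Let $\Psi_\e[f]=\int_{\Pi_\e}G_\e f$, and let $K_\e[f]$ be the corresponding velocity. We omit the index when $\e=0$. If $\int\om_0=0$, then $u^\e=K_\e[\om^\e]$, which is $O(|z|^{-2})$ at infinity; see \cite[Sections 2, 3]{La}. All vorticities below are supported in a fixed ball. For $j=1,2,3$ set
$$c_j[f]=-\frac1\pi\int f\Im\zeta^{-j},\quad \tilde c_j[f]=-\frac1\pi\int f\Im\zeta^{j},\quad c_*[f]=-\frac1{2\pi}\int \frac f{\bar z}.$$
We also write $\|f\|_{-1}=\sup\{\int fg:\ |g|\le1,\ |\na g|\le 1\}$.

\begin{lemma}\label{BS}
\begin{itemize}
\item[(a)] $|K_\e[f](z)|\le Cr^{-1/2}\int|f(z')|\,|z-z'|^{-1}\le Cr^{-1/2}\|f\|_\infty$. If $d\ge d_0\ge\sqrt\e$ on $\supp f$, then
$$|K_\e[f]|\le Cr^{-1/2}d_0^{-1}\|f\|_\infty^{2/3}\|f\|_{-1}^{1/3}.$$
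\item[(b)] If $\supp f\subset B(1,\tau)$ with $\tau\le1/10$, then $|K[f]|\le C\tau^{5/2}r^{-3/2}\|f\|_\infty$ and $|c_j[f]|\le C\tau^{2+j/2}\|f\|_\infty$.
\item[(c)] Near $z=0$ and near $z=1$ respectively,
\begin{gather*}
\Bigl|\na_\zeta\Bigl(\Psi[f]-\sum_{j\le3}\frac{c_j[f]}j\Im\zeta^j\Bigr)\Bigr|\le C|\zeta|^3\log\frac1{|\zeta|}\,\|f\|_\infty,\\
|K[f]+\tfrac12\tilde c_2[f]|\le C\bigl(|\tilde c_1[f]|r^{-1/2}+r^{1/2}\|f\|_\infty\bigr).
\end{gather*}
\item[(d)] If $|f|\le d^{10}$, then $|K_\e[f]-K[f]|\le C\e r^{-1/2}$ in $\Pi_\e$, and near $0$
$$\na_w(\Psi_\e[f]-\Psi[f])=\e\na_w\Im(c_*[f]w)+O(\e|w|+\e^2).$$
\end{itemize}
\end{lemma}

\begin{proof}
We have $|T\overline{T'}-(1+\e)^2|\ge|T-T'|\ge c|z-z'|$ and $|dT/dz|\le Cr^{-1/2}$. So the kernel of $K_\e$ is $O(r(z)^{-1/2}|z-z'|^{-1})$, and its gradient in $z'$ is $O(r(z)^{-1/2}r(z')^{-1/2}|z-z'|^{-2})$. This gives (a); for the second bound, cut the kernel off where $d(z')\le d_0/2$ and split it at $|z-z'|=(\|f\|_{-1}/\|f\|_\infty)^{1/3}$.

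For $\e=0$,
\begin{equation}\label{green}
\begin{aligned}
G_0&=\frac1{2\pi}\log\Bigl|\frac{\zeta-\overline{\zeta'}}{\zeta-\zeta'}\Bigr|,\qquad |\na_\zeta G_0|=\frac{\Im\zeta'}{\pi|\zeta-\zeta'||\zeta-\overline{\zeta'}|},\\
G_0&=-\frac1\pi\sum_{j\ge1}\frac1j\Im\zeta^j\,\Im\zeta'^{-j}\quad\text{if }|\zeta|<|\zeta'|.
\end{aligned}
\end{equation}
The Jacobian of $\zeta'\mapsto z'$ is $O(|\zeta'|^2)$. When $|\zeta'|\ge2|\zeta|$, the terms $j\ge4$ have gradient $O(|\zeta|^3|\zeta'|^{-4})$. The region $|\zeta'|\le2|\zeta|$ contributes $O(|\zeta|^3)$ to each term in (c). This proves the first part of (c). The same formulas hold in the variable $-1/\zeta$, whose square is $1/z-1$. They give (b) and the second part of (c).

In (d), we have $|T'|-1\ge cd(z')$, so $|f|\le C\e^5$ where $|T'|-1\le\sqrt\e$. This region is handled by (a). Elsewhere we expand
$$G_\e-G_0=\frac1{2\pi}\log\Bigl|1-\frac{2\e+\e^2}{T\overline{T'}-1}\Bigr|+\text{const}.$$
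Up to $O(\e^2)$ in the $T$-gradient, this gives $-\frac\e\pi\Re\int f/(T\overline{T'}-1)$. The last integral is bounded in $C^2(\{|T|\ge1\})$, and its derivative at $T=-1$ is $-\int f/(4\bar z')$. Finally $T+1=2iw+O(w^2)$.
\end{proof}

\section{Two model flows}

\subsection{Stirring near an endpoint}
Consider, in the upper half-plane, the system with one real control $v$:
\begin{equation}\label{model}
\frac{dW}{ds}=\frac{\overline W^2+v(s)}{|W|^2}.
\end{equation}
Write $W=X+ip$, $q=X^3/3+Xp^2$ and $H=\Im W^3/3$. Then $(q,p)$ are global coordinates, in which \eqref{model} reads $\dot q=v+H_p$, $\dot p=-H_q$. Let $W_0=3/4+i$ have coordinates $(q_0,1)$. For small $\lambda>0$ we set
$$q=q_0+\lambda^2Q,\qquad p=1+\lambda^3P.$$
Jets are always taken at $(Q,P)=0$. The $J$-jets of local diffeomorphisms with Jacobian one form a manifold. A chart $\mathsf j$ near the identity is defined by
$$\mathsf j\bigl(e^{\xi_1h_1}\circ e^{\xi_2h_2}\circ\cdots\bigr)=\xi,$$
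where the $h_i$ are the monomials in $(Q,P)$ of degrees $1,\dots,J+1$, and $e^{th}$ is the Hamiltonian flow of $h$. Let $\mathcal B$ be a small closed ball centered at $\xi=0$.

\begin{lemma}\label{stir}
Given $J$ and $\eta'>0$, there are $\lambda>0$, durations $S_\xi>0$ and controls $v_\xi\in C_c^\infty(0,S_\xi)$, depending continuously on $\xi\in\mathcal B$, with the following properties. The trajectories issued from $W_0$ stay in a compact subset of the half-plane. The time-$S_\xi$ map $F_\xi$, written in the coordinates $(Q,P)$, satisfies $\xi-\mathsf j(F_\xi)\in\frac14\mathcal B$. If $v_\xi$ is replaced by $v_\xi+\lambda^3E$ with $E$ constant, then
$$\bigl|\pd_EF_\xi(0)|_{E=0}-(1,0)\bigr|\le\eta'.$$
\end{lemma}

\begin{proof}
A \emph{word} is a finite composition of translations in $q$ and of forward flows of $H+\lambda^3Ep$. Let $\mathcal A$ be the set of polynomials $h(Q,P,E)$ with the following property. Take any compact subset of $\R^3$ on which $e^{th}$ exists for $0\le t\le t_0$, any $C^l$ norm and any tolerance. Then, for all small $\lambda$, the maps $e^{th}$ are approximated within this tolerance by a word whose letters depend continuously on $t$.

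The set $\mathcal A$ is closed under limits of bounded degree, and Trotter's product formula shows that it is a convex cone. By the commutator formula for flows, $\mathcal A\cap(-\mathcal A)$ is a Lie algebra. The flows of its quadratic elements preserve $\mathcal A$ by conjugation.

For fixed $\lambda$, Trotter's formula approximates by words the forward flow of
$$\mathcal H+\theta\lambda^3Ep,\qquad \mathcal H=cp+\sum\theta_iH(q+s_i,p),\quad \theta_i>0,\quad\theta=\sum\theta_i .$$
On the line $p=1$, with $y=1/(1+X^2)\in(0,1]$, one computes
\begin{gather*}
H_q=2Xy,\qquad H_{qp}=2Xy(1-4y^2),\qquad H_{qqq}=8Xy^4(1-3y),\\
H_{qq}=2y^2(2y-1),\qquad H_{pp}=-14+20y+8y^2-16y^3\le-\tfrac{28}{27}.
\end{gather*}
The first three functions are odd in $q$ and linearly independent. The fourth is even and changes sign. Hence no nontrivial combination of these four is nonnegative, and their values generate all of $\R^4$ as a convex cone. We can therefore prescribe $\mathcal H_q,\mathcal H_p,\mathcal H_{qq},\mathcal H_{qp},\mathcal H_{qqq}$ at $(q_0,1)$, and we always have $\mathcal H_{pp}<0$ there.

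Give $Q,P,E$ the weights $2,3,3$. If time is rescaled by the appropriate power of $\lambda$, only the nonconstant Taylor terms of lowest weight survive as $\lambda\to0$. Thus $\mathcal A$ contains
$$\pm Q,\quad\pm P,\quad\pm Q^2,\quad\pm QP,\quad \pm Q^3-\gamma_\pm P^2+\theta_\pm EP,$$
for some $\gamma_\pm,\theta_\pm>0$. Conjugate the last two elements by $(Q,P)\mapsto(sQ,P/s)$, normalize, and let $s\to\infty$ or $s\to0$. This gives $\pm Q^3\in\mathcal A$ and $-P^2\in\mathcal A$. The flow of $-P^2-Q^2$ is periodic, so $P^2+Q^2\in\mathcal A$. It follows that $P^2\in\mathcal A$ and $EP\in\mathcal A$.

Now $\mathcal A\cap(-\mathcal A)$ is invariant under $SL_2(\R)$, so it contains all cubics in $(Q,P)$. Brackets with $Q^2P$ give all powers of $Q$, and invariance gives all polynomials in $(Q,P)$.

We can thus approximate $e^{EP}\circ e^{\xi_1h_1}\circ e^{\xi_2h_2}\circ\cdots$ in $C^{J}$ near $(Q,P,E)=0$ by a word depending continuously on $\xi$. For this, write $e^{\xi_ih_i}=e^{(\xi_i+t_0)h_i}\circ e^{-t_0h_i}$, with $t_0$ the radius of $\mathcal B$. Finally, replace each translation by a sufficiently short smooth pulse of $v$.
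\end{proof}

\subsection{Mixing and unmixing}
Fix a nonzero radial $\chi_0\in C_c^\infty(\{1<|x|<2\})$ with $0\le\chi_0\le1/2$. For a unit vector $e$, let $\phi(x)=e\cdot x$ and $\beta=\chi_0\phi$. With $\mathsf D=\operatorname{diag}(2,1/2)$, consider the area preserving maps
$$\Phi=\mathsf D\mathsf R_m\circ\cdots\circ\mathsf D\mathsf R_1,\qquad \mathsf R_j(x)=e^{i(\varphi_j+\Lambda_j|x|^2)}x,$$
where $\varphi_j\in[0,2\pi]$ and $\Lambda_j\in[\Lambda,2\Lambda]$. Put $L=\Lambda^m$. For real $|y|\le L$ let
$$Y_y(x)=\Phi^{-1}\bigl(\Phi(x)+(y/L,0)\bigr),\qquad \mathcal F(y)=\int\beta\,(\phi\circ Y_y-\phi).$$

\begin{lemma}\label{echo}
There are $c\in(0,1)$ and $C$, depending only on $m$, such that for every $e$ and all large $\Lambda$ one can choose $\varphi_j,\Lambda_j$ so that
\begin{itemize}
\item[(a)] $\|\beta\circ\Phi^{-1}\|_{-1}\le CL^{-1/16}$;
\item[(b)] $-Cy^2-C|y|/\Lambda\le\mathcal F(y)\le C|y|/\Lambda$, and $\mathcal F(y)\le-cy^2+C/\Lambda$ for $|y|\le c$.
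\end{itemize}
\end{lemma}

\begin{proof}
Choose all the parameters independently and uniformly. Points of $\supp\beta$ stay in the annulus $2^{-m}\le|x|\le2^{m+1}$. Let $V(x,x')=\bigl||x|^2-|x'|^2\bigr|^{-1/4}$. We claim that if $F(x,x')$ is odd in $x'$ and $|F|\le V$, then on this annulus
\begin{equation}\label{two}
|\mathbb E\,F(\mathsf D\mathsf R_jx,\mathsf D\mathsf R_jx')|\le C\Lambda^{-1/4}V(x,x').
\end{equation}
Write $\mathsf R_jx=|x|e^{i\theta}$ and $\mathsf R_jx'=|x'|e^{i(\theta+\psi)}$. Then $\theta$ is uniform, and $\psi$ is independent of $\theta$ and uniform on an interval of length $l=\Lambda V^{-4}$. The quantity $|\mathsf D\mathsf R_jx|^2-|\mathsf D\mathsf R_jx'|^2$ is a constant plus a sinusoid in $2\theta$, of amplitude
$$\tfrac{15}8\bigl||x|^2-|x'|^2e^{2i\psi}\bigr|\ge c|\sin\psi|.$$
So the average of $F$ over $\theta$ is $O(|\sin\psi|^{-1/4})$. It changes sign under $\psi\mapsto\psi+\pi$, so full periods cancel, and its mean over any interval of length $l$ is $O(l^{-1/4})$. This proves \eqref{two}.

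The expectation in \eqref{two} is again odd in $x'$. Iterate, starting from $F=\sin(\xi\cdot x)\sin(\xi\cdot x')$, and integrate against $\beta(x)\beta(x')$. We find that the Fourier transform of $\beta\circ\Phi^{-1}$ has mean square $O(L^{-1/4})$, uniformly in $\xi$. Hence $\mathbb E\|\beta\circ\Phi^{-1}\|_{H^{-2}}^2\le CL^{-1/4}$. By interpolation with $L^2$, (a) holds with probability as close to one as we wish, if $C$ is large.

On bounded sets $|\na^l\Phi^{\pm1}|\le CL^l$. Since $\chi_0\circ\mathsf R_1=\chi_0$, we have $|\chi_0\circ Y_y-\chi_0|\le C|y|/\Lambda$. As $Y_y$ preserves area,
$$\mathcal F(y)=-\frac12\int\chi_0\,(\phi\circ Y_y-\phi)^2+O(|y|/\Lambda).$$
Moreover $\phi\circ Y_y-\phi=yZ+O(y^2)$, where $Z=\pm L^{-1}(D\Phi\,e^\perp)_2$ is bounded. It remains to show that $\int\chi_0Z^2\ge c$ with probability at least $c$. Let $x_j$ be the position of $x$ just after the rotation $\mathsf R_j$. The chain rule gives
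$$D\Phi(x)e^\perp=(x\cdot e^\perp)\prod_{j\le m}(2\Lambda_j)\prod_{j<m}\bigl(\mathsf Dx_j\cdot\mathsf D(ix_j)\bigr)\ \mathsf D(ix_m)+O(\Lambda^{m-1}).$$
The arguments of the $x_j$ are independent and uniform, and $\mathsf Dx\cdot\mathsf D(ix)=-\frac{15}{4}\Re x\Im x$. Hence $\mathbb E\int\chi_0Z^2\ge c$, which suffices because $Z$ is bounded.
\end{proof}

\section{Flow in the exterior of the plate}

We build the flow from its state at the critical time $t=0$. The initial time will be slightly negative. Fix $k$, and set
$$\nu=2k+41,\quad\alpha=3\nu-1,\quad\delta=10^{-4}\alpha^{-2},\quad\gamma=5\delta/2,\quad\sigma(t)=\kappa t^\nu .$$
Since $\nu$ is odd, $\sigma$ is increasing when $\kappa>0$. Note that $\sigma'\sigma^2$ is a multiple of $t^\alpha$.

\subsection{The background vorticity}
For $f$ compactly supported in $\Pi$, the Taylor coefficients in time of the solution issued from $f$ are given by
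\begin{equation}\label{rec}
f^0=f,\qquad (j+1)f^{j+1}=-\sum_{i+l=j}K[f^i]\cdot\na f^l.
\end{equation}
We shall impose finitely many polynomial conditions on $f$:
\begin{gather}
\tilde c_1[f]=0,\qquad\tilde c_2[f]=2,\label{C1}\\
\int f=0,\qquad\Re c_*[f]=\kappa,\qquad\sum_{j\le\alpha}t^j(c_1,c_2,c_3)[f^j]=(0,0,4\sigma'(t)).\label{C2}
\end{gather}
Condition \eqref{C1} says that the velocity at $z=1$ equals $-1$. Since $\Im c_*$ is a multiple of $c_2$, \eqref{C2} implies $c_*[f]=\kappa$.

\begin{lemma}\label{back}
For some $\kappa>0$ there is $\hat f\in C_c^\infty(\Pi)$ which satisfies \eqref{C1}--\eqref{C2}, and at which the differentials of these conditions are linearly independent.
\end{lemma}

\begin{proof}
Take $\bar f$ smooth and odd in both Cartesian variables, equal in the first quadrant to a bump of one sign located far away. The solution in the whole plane keeps these symmetries, so it is also a solution in $\Pi$. Its stream function is $s(t)z_1z_2+O(|z|^4)$ with $s(0)\ne0$. After multiplying $\bar f$ by a constant, all the conditions hold with $\kappa=0$. By the implicit function theorem, it suffices to prove independence at $\bar f$.

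Test the differentials on $\varrho^{-2}g(z/\varrho)$, with $g\in C_c^\infty(\C\setminus\R_+)$ and $\varrho\to0$. The part of the linearization of \eqref{rec} carried by $\supp\bar f$ stays bounded. The other part is transported by the background flow. Hence the differential of $c_i[f^j]$ equals
$$\varrho^{-i/2}\Bigl(\int g\,p_j(\mathcal L)\Im w^{-i}+o(1)\Bigr),\qquad\mathcal L=z_1\pd_1-z_2\pd_2=\bar z\pd_z+z\pd_{\bar z},$$
where $p_j$ is a polynomial of degree exactly $j$. For fixed $i$, the functions $\mathcal L^j\Im w^{-i}$ are independent, because their highest angular frequencies are $i/2+2j$. The functional $\Re c_*$ has the same order as those with $i=2$, but its kernel is even in $z_2$ and theirs are odd. The functionals $\int f$, $\tilde c_1$ and $\tilde c_2$ have the orders $1$, $\varrho^{1/2}$ and $\varrho$. Looking at the largest order present in a linear relation, we see that the relation is trivial.
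\end{proof}

\subsection{The scales}\label{scales}
The last parameter to be chosen is a small $\tau_1>0$. For $n\geq1$ let
\begin{gather*}
\tau_{n+1}=\tau_n^{1.001},\qquad\sigma_n=\sigma(\tau_n),\qquad\ell_n=\sigma_n\tau_n^\delta,\\
h_n=\tau_n^{1+6\delta},\qquad\rho_n=\tau_n^{\delta/100},\qquad a_n=\tau_n^A .
\end{gather*}
From now on, constants are independent of $\tau_1$, $n$, $\e$ and of the parameters of Subsection \ref{tapes}. The symbol $o(1)$ denotes a quantity which tends to zero with $\tau_1$, with the same uniformity. We write $X\preceq Y$ if $X\le C\tau_n^{-C'}Y$, where the exponent $C'$ \emph{depends only on $k$}. This symbol is used finitely many times, and we take $A$ larger than $10^5$ times $\alpha$ and all these exponents. Thus $X\preceq Y$ implies $X\le a_n^{-10^{-4}}Y$.

Let $m=J=\lceil300A/\delta\rceil$ and $R=4^{m+1}$. With the constants $c,C$ of Lemma \ref{echo}, set
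\begin{equation}\label{const}
\mu=c^3/2,\quad\mathcal G=c/\mu,\quad M=20R,\quad\eta=\min\bigl(\mu/4,\,1/(8C\mathcal G^2)\bigr).
\end{equation}
Choose $\eta'$ small in terms of these numbers and of $m$, and apply Lemma \ref{stir}.

Stage $n$ takes place near $w=\ell_nW_0$. We use there the variables
$$W=w/\ell_n,\qquad s=(\sigma(t)-\sigma_n)/\ell_n,\qquad x=(Q,P)/\rho_n .$$
The area element is $4\lambda^5\ell_n^4\rho_n^2\,dx$. We define the unit vector $e$, and a constant $\mathsf h>0$, by
\begin{equation}\label{Hlab}
H(w)=\ell_n^3\bigl(H(W_0)+\mathsf h\rho_n\phi(x)+O(\rho_n^2)\bigr)\quad\text{for bounded }x.
\end{equation}
With $I_n=\lceil\rho_n^{-10}\rceil$, put
\begin{equation}\label{Ln}
\mathcal M_n=4\lambda^5\mathsf h\,a_n\ell_n^7\rho_n^3,\qquad\e_n=\frac{\mathcal M_{n+1}}{\pi\kappa\sigma_n^4},\qquad L_n=\frac{4\mathcal G\lambda^3\rho_n\ell_n^2\sigma'(\tau_n)}{\kappa\e_nI_n}.
\end{equation}
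Then $M\e_n\le a_{n+1}\preceq\e_n$, $a_{n+2}=o(\e_n)$ and $a_{n+1}^{-1}\preceq L_n\preceq a_{n+1}^{-1}$. In particular $L_n^{1/m}\le1/\rho_n$. Let $\Phi_n$ and $\mathcal F_n$ be given by Lemma \ref{echo} with $L=L_n$.

The \emph{program} of stage $n$ is the following list of maps $\Theta_{n,i}$ of the variable $x$. Each factor $\mathsf R_j$ or $\mathsf D$ of $\Phi_n$ is the time-one map of an obvious flow, and we cut it into $\lceil\rho_n^{-4}\rceil$ equal steps. Then come $I_n$ \emph{waiting steps}, equal to the identity. Then come the inverses of the first steps, in reverse order. There are at most $2I_n\le\tau_n^{-\delta/4}$ steps, and their composition is the identity. In the variables $(Q,P)$, each step is $o(1)$-close to the identity in $C^{J+1}$ near $0$.

\subsection{Tapes and packets}\label{tapes}
Fix a number $N$ of stages. The \emph{parameters} are, for each $n\le N$, a point $\xi_{n,i}\in\mathcal B$ for every step of the program, and a function $f_{P,n}$, the packet, such that
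$$|f_{P,n}|\le a_n,\qquad\|f_{P,n}\|_{W^{\alpha+2,\infty}}\le a_n^{1/2},\qquad\supp f_{P,n}\subset\mathcal R_n(0).$$
Here, for $t\le\tau_n$,
$$\mathcal R_n(t)=\Bigl\{\Bigl|\arg w-\frac\pi3\Bigr|\le\frac\pi{12},\quad\frac12\le\frac{|w|}{\ell_n+\sigma_n-\sigma(t)}\le2\Bigr\}.$$
With the $C^{\alpha+1}$ topology on the packets, the parameters form a compact convex set.

Let $v_n(s)$ be the concatenation of the controls $v_{\xi_{n,i}}$, starting at $s=0$. It occupies a time interval $[\tau_n,\tau_n']$, the $n$-th \emph{window}, and $\tau_n'/\tau_n=1+O(\tau_n^{3\delta/4})$. We want $c_1$ to be close to
$$b_n(t)=4\ell_n^2\sigma'(t)v_n(s)$$
in this window. We have $|b_n^{(j)}|\le C\tau_n^{\alpha+2\delta-(1+\delta)j}$ and $\|b_n\|_{L^1}\le C\tau_n^{\alpha+1+\gamma}$. Abel's equation
$$b_n(t)=\frac1\pi\int_t^\infty g_n(y)\sqrt{y-t}\,dy$$
is solved by $g_n(y)=2\int_y^\infty b_n''(t)(t-y)^{-1/2}dt$, which vanishes for $y\ge\tau_n'$.

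Let $\chi_1$ be smooth, with values in $[0,1]$, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[3/4,\infty)$. Let $\chi_2\in C_c^\infty(1,2)$ have integral one. The $n$-th tape is
$$f_{T,n}(1+y_1+iy_2)=\chi_1(y_1/\tau_n)\,g_n(y_1)\,h_n^{-1}\chi_2(y_2/h_n).$$
It satisfies
\begin{equation}\label{tape}
|\na^lf_{T,n}|\le C\tau_n^{\alpha-3/2}h_n^{-1-l},\qquad\|f_{T,n}\|_{L^1}\le C\tau_n^{\alpha-1/2}.
\end{equation}
Since
\begin{equation}\label{ker}
-\Im\zeta^{-1}=\Re\sqrt{z-1}+O(|z-1|^{3/2}),
\end{equation}
a tape translated with velocity $-1$ contributes to $c_1$ approximately
$$B_n(t)=\frac1\pi\int f_{T,n}(z)\Re\sqrt{z-1-t}.$$

\begin{lemma}\label{abel}
We have $|B_n^{(j)}(0)|\le C\tau_n^{\alpha+\gamma-j}$ for $j\le\alpha$, and for all real $t$
$$\Bigl|B_n(t)-b_n(t)-\sum_{j\le\alpha}B_n^{(j)}(0)\frac{t^j}{j!}\Bigr|\le C|t|^\alpha\tau_n^\gamma\min(1,|t|/\tau_n).$$
\end{lemma}

\begin{proof}
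The difference $B_n-b_n$ has two sources. The first is the cutoff $\chi_1$. For $y\le3\tau_n/4$, integration by parts gives $|g_n^{(j)}(y)|\le C\|b_n\|_{L^1}(\tau_n-y)^{-5/2-j}$. The second is the height of the tape. The function $\Re\sqrt{y_1+iy_2}-\sqrt{(y_1)_+}$ is $O(h_n^{1/2})$, and its $j$-th derivative in $y_1$ is $O(h_n\tau_n^{-1/2-j})$ when $y_1\ge\tau_n/4$. Together with \eqref{tape}, these bounds give
$$|B_n-b_n|\le C\tau_n^{\alpha+\gamma}(1+|t|/\tau_n)^{1/2}\quad\text{on }\R,$$
and $|B_n^{(j)}|\le C\tau_n^{\alpha+\gamma-j}$ for $|t|\le\tau_n/4$ and $j\le\alpha+1$. The result follows from Taylor's formula when $|t|\le\tau_n/4$, and term by term otherwise.
\end{proof}

We take as data $f=f_B+\sum_{n\le N}(f_{T,n}+f_{P,n})$, with $f_B$ close to $\hat f$. These \emph{pieces} have disjoint supports. We denote by $f^j_B,f^j_{T,n},f^j_{P,n}$ the corresponding parts of $f^j$.

\begin{lemma}\label{formal}
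One can choose $f_B=\hat f+o(1)$, in a fixed finite dimensional subspace of $C_c^\infty(\Pi)$ and continuously in the parameters, so that $f$ satisfies \eqref{C1}--\eqref{C2}. Moreover, for $j\le\alpha$ and $j+l\le\alpha+1$,
\begin{equation}\label{fj}
\begin{gathered}
|\na^lf_B^j|\le C,\qquad|\na^lf^j_{P,n}|\preceq a_n^{1/2},\\
|\na^l(f^j_{T,n}-\pd_1^jf_{T,n}/j!)|\le C\tau_n^{\alpha-1}h_n^{-1-j-l}.
\end{gathered}
\end{equation}
For $i<\alpha$, we have $|K[f^i]|\le Cr^{-3/2}$, and $|K[f^i]|\le C\tau_n^{-i}$ on the $n$-th tape.
\end{lemma}

\begin{proof}
Choose a finite dimensional space on which the differentials of Lemma \ref{back} are a basis of the dual. The linear conditions \eqref{C1} are restored by an $o(1)$ correction in this space. Let $f_B$ vary in a bounded set of further corrections which preserve \eqref{C1}. We prove \eqref{fj} for all of these, by induction on $j$.

Suppose that it holds up to the order $i<\alpha$. By Lemma \ref{BS}(b), $|K[f^i_{T,n}]|\le C\tau_n^{1/2}r^{-3/2}$. Hence $|K[f^i]|\le Cr^{-3/2}$. For $i=1$ the function $f^1$ is bounded, so $|K[f^1]|\le Cr^{-1/2}$. For $i=0$, \eqref{C1} gives $|K[f]+1|\le Cr^{1/2}$ near $1$. Interior elliptic estimates on balls of radius $h_n$ now give, on the $n$-th tape,
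$$|\na^l(K[f^i]+\mathbf 1_{i=0})|\le C\tau_n^{1/2-i}h_n^{-l}.$$
In the same way $|\na^lK[f^i]|\preceq1$ on the $n$-th packet, and $|\na^lK[f^i]|\le C$ on the background. Inserting this in \eqref{rec} gives \eqref{fj} at the next order.

By \eqref{fj} and \eqref{ker},
\begin{equation}\label{cj}
(c_1,c_2,c_3)[f^j_{T,n}]=\bigl(B_n^{(j)}(0)/j!,\,0,\,0\bigr)+O(\tau_n^{\alpha-j+1/4}),\qquad j\le\alpha.
\end{equation}
So the direct contribution of all tapes and packets to \eqref{C2} is $o(1)$. The velocities which they induce on the background, for $i<\alpha$, are $o(1)$ with all derivatives. Thus they change \eqref{C2} by a polynomial map of $f_B$ which has bounded degree and is $o(1)$ on a fixed ball. This map is then $o(1)$ in $C^1$, and the inverse function theorem concludes the proof.
\end{proof}

For arbitrary parameters, a packet might reach the plate. We therefore define $\om$, for $|t|\le2\tau_1$, as the solution with $\om(0)=f$ of the transport equation whose stream function is
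$$\chi_1(\varsigma^{-1}\log|T|)\,\Psi[\om].$$
Here $\varsigma>0$ is so small that the cutoff equals one where $d\ge a_N$. Away from $\Gamma$, the operator $K$ differs from the Biot--Savart operator of the plane by a smoothing operator. The classical theory therefore gives a unique $C^1$ solution, which depends continuously on $f$. We write $u=K[\om]$, and $\om_B,\om_{T,n},\om_{P,n}$ for the transported pieces. Since $|\Psi[\om]|\le C\log|T|$, the truncated velocity is also $O(r^{-1/2})$, uniformly in $\varsigma$. In particular the background moves by $o(1)$, and the usual local estimates bound it in $C^{k+1}$.

\section{{\it A priori} estimates}

\subsection{Motion of the tapes}

\begin{lemma}\label{motion}
For $|t|\le2\tau_1$, each trajectory $Z$ in the $n$-th tape satisfies
$$|Z(t)-Z(0)+t|\le C|t|(|t|+\tau_n)^{2/5},\qquad d(Z(t))\ge h_n^2.$$
Moreover $|\na\om_{T,n}|\le\tau_n^{\alpha-4}$.
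\end{lemma}

\begin{proof}
Cut off the kernels of $\tilde c_1$ and $\tilde c_2$ at distance $|t|^{2/3}$ from $1$, and use the transport equation for the outer part. With \eqref{C1}, this gives $|\tilde c_1[\om(t)]|\le C|t\log|t||$ and $|\tilde c_2[\om(t)]-2|\le C|t|^{2/3}$. By Lemma \ref{BS}(c),
\begin{equation}\label{uE}
|u+1|\le C(|t|^{2/5}+r^{1/2})\quad\text{near $1$, where }r\ge|t|^{11/10}.
\end{equation}
This proves the first bound as long as $r(Z)\ge|t|^{11/10}$ and $d(Z)\ge a_N$. We close the argument by continuity. For $|t|\le10\tau_n$, the first bound gives $\Im Z\ge h_n/2$. For $|t|\ge10\tau_n$, it gives $r(Z)\ge|t|/2$. In both cases $r(Z)\ge2|t|^{11/10}$. For $t\le0$ the particle lies to the right of the plate, and $d(Z)=r(Z)\ge\tau_n/4$. For $t\ge10\tau_n$ it lies above the plate. Odd reflection, \eqref{uE} and the log-Lipschitz estimate then give, for $y=\Im Z$,
$$|\dot y|\le Cy\,(t^{-3/5}+|\log y|).$$
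Hence $y\ge h_n^2$.

As long as the tapes have gradient at most one, Schauder's estimate on $B(Z,r/4)$, after odd reflection if this ball meets $\Gamma$, gives $|\na u(Z)|\le C|t|^{-7/10}$. The time integral of this bound is $o(1)$. So the gradient of each tape at most doubles, and \eqref{tape} gives the last claim.
\end{proof}

\subsection{The coefficients at the origin}

\begin{proposition}\label{signal}
For $|t|\le2\tau_1$,
$$(c_1,c_2,c_3)[\om(t)]=\Bigl(\sum_nb_n(t),\ 0,\ 4\sigma'(t)\Bigr)+O(|t|^{\alpha+\gamma}).$$
\end{proposition}

\begin{proof}
For each piece $\iota$, let $\Delta_\iota=\om_\iota-\sum_{j\le\alpha}t^jf^j_\iota$. In view of \eqref{C2}, we must estimate $c_i[\sum\Delta_\iota]$. Fix $t_*\le2\tau_1$ and consider $|t|\le t_*$. Let $\vartheta=1/(10\alpha)$ and $\bar\tau=t_*^{1-\vartheta}$. Call the $n$-th tape \emph{near} if $\tau_n\le\bar\tau$, and \emph{far} otherwise. By \eqref{fj},
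$$|\na^lf^j_{T,n}|\le C\tau_n^{\alpha-5/2-j-l-\vartheta/10}.$$
Set
$$\mathcal E(t)=\|\Delta_B\|_\infty+\sum_n\|\Delta_{P,n}\|_\infty+\sum_{\rm far}\tau_n^{5/2}\|\Delta_{T,n}\|_\infty,\qquad u^{\rm app}=\sum_{i<\alpha}t^iK[f^i].$$
By Lemma \ref{motion}, the $n$-th tape stays in $B(1,C(\tau_n+t_*))$. Apply Lemma \ref{BS}(a) and (b) to the differences in $\mathcal E$, to the terms $t^\alpha f^\alpha_\iota$ of the same pieces, and to the near tapes and their part of $u^{\rm app}$. We obtain
$$|u-u^{\rm app}|\le Cr^{-3/2}\bigl(\mathcal E+t_*^{\alpha-1/8}\bigr).$$
The derivative of $\Delta_\iota$ along the trajectories is
$$-(u-u^{\rm app})\cdot\sum_{j\le\alpha}t^j\na f^j_\iota-\sum_{\substack{i<\alpha,\ j\le\alpha\\ i+j\ge\alpha}}t^{i+j}K[f^i]\cdot\na f^j_\iota.$$
In the first term, the gradients absorb the factor $r^{-3/2}$, summably over the pieces in $\mathcal E$. The second term is $O(|t|^\alpha\tau_n^{-7/2-\vartheta/10})$ on a far tape. Its norms on the background and the packets add up to $O(|t|^\alpha)$. Gronwall's lemma gives
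$$\mathcal E\le C\bigl(t_*^{\alpha+7/8}+t_*^{\alpha+1}\bar\tau^{-1-\vartheta/10}\bigr)\le Ct_*^{\alpha+\vartheta/2}\le Ct_*^{\alpha+\gamma}.$$
These pieces contribute $O(\mathcal E)$ to each $c_i$.

For a near tape, use Lemma \ref{motion}, \eqref{tape}, \eqref{ker} and the fact that $\Re\sqrt z$ is $\frac12$-H\"older on $\C$. The kernels of $c_2$ and $c_3$ are $O(|z-1|)$. Hence
$$(c_1,c_2,c_3)[\om_{T,n}(t)]=(B_n(t),0,0)+O(\bar\tau^{7/10}\tau_n^{\alpha-1/2}).$$
Subtract the Taylor polynomial using \eqref{cj}. Summed over the near tapes, the errors are $O(\bar\tau^{\alpha+1/5})=O(t_*^{\alpha+\gamma})$. By Lemma \ref{abel}, the main terms add up to $\sum b_n(t)+O(|t|^{\alpha+\gamma})$. Far tapes have $b_n(t)=0$. Taking $t_*=|t|$ ends the proof.
\end{proof}

\subsection{Motion near the origin}\label{origin}
By Proposition \ref{signal} and Lemma \ref{BS}(c), the trajectories of $u$ near $0$ satisfy
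\begin{equation}\label{ode}
4|w|^2\dot w=4\sigma'\bar w^2+\sum_nb_n+O\bigl(|t|^{\alpha+\gamma}+|w|^3\,|\log|w||\bigr).
\end{equation}
Let $\om^{<n}$ be the sum of the background, all the tapes, and the packets of index less than $n$. Let $u^{<n}=K[\om^{<n}]$. Since $|\om-\om^{<n}|\le a_n$, the field $u^{<n}$ also satisfies \eqref{ode} where $|w|\ge a_n^{1/3}$. We draw three consequences.

\emph{The larger packets wait.} For $0\le t\le2\tau_{j+1}$ and $|w|\ge\sigma_j/10$, the time integral of $|\dot w/w|$ is $o(1)$. So during this time the $j$-th packet hardly moves, and the smaller packets stay in $|w|\le\sigma_j/8$. In particular,
\begin{equation}\label{gap}
\om^{<n}=0\quad\text{for }|w|\le\sigma_{n-1}/4,\quad0\le t\le2\tau_n,
\end{equation}
where $\sigma_0$ denotes a fixed small constant.

\emph{The approach.} Start from $w=\ell_n(W_0+o(1))$ at time $\tau_n$. Follow $u^{<n}$ backwards to time $0$, and then $u$ to time $-\tau_1$. We claim that this trajectory stays in $\mathcal R_n(t)$. In this region $|\sigma|/|w|\le C\tau_n^{-\delta}$, and $|\sigma|/|w|\le C$ when $t\le2\tau_{n+1}$. Since $\gamma>2\delta$, equation \eqref{ode} becomes
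$$-\frac d{dt}\log w=\frac{\sigma'}{|w|}\bigl(e^{-3i\theta}+o(1)\bigr)+O(|\log|t||),\qquad\theta=\arg w-\frac\pi3 .$$
The integral of the last term is $o(1)$. Up to this error, in backward time $\theta$ is attracted to $0$, and $|w|$ grows at a rate between $0.7$ and $1+o(1)$ with respect to $-\sigma$. As $|W_0|=5/4$ and $|\arg W_0-\pi/3|<\pi/24$, the claim follows.

Let $\beta_n^\flat$ be transported by $u^{<n}$ on $[0,\tau_n]$, with $\beta_n^\flat(\tau_n)=a_n\beta(x)$. By \eqref{gap} and Cauchy's estimates, we have on $\mathcal R_n(t)$
\begin{equation}\label{lip}
|\na u^{<n}|\le C_0\sigma'/|w|+C|\log|t||,
\end{equation}
with $C_0$ absolute, and $|\na^lu^{<n}|\preceq1$ for $l\le\alpha+2$. The exponential of the time integral of \eqref{lip} is $\preceq1$. Therefore
\begin{equation}\label{flat}
\supp\beta^\flat_n(t)\subset\mathcal R_n(t),\qquad\|\beta_n^\flat(t)\|_{C^{\alpha+2}}\preceq a_n.
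\end{equation}

\emph{The window.} With $\om_{P,N+1}=0$, define
$$U_n=K\bigl[\om^{<n}+\chi_1(|w|/\sigma_n)\,\om_{P,n+1}\bigr].$$
In the $n$-th window this field is irrotational for $|w|<\sigma_n/2$. In the variables $(W,s)$, its trajectories solve \eqref{model} with $v=v_n$, up to an antiholomorphic error in the numerator. By \eqref{ode}, this error is $O(\tau_n^{\delta/2})$ on bounded sets. So the flow map $F_{n,i}$ of $U_n$ over the $i$-th step is $o(1)$-close to $F_{\xi_{n,i}}$, in $C^{J+1}$ on a fixed neighborhood of $(Q,P)=0$.

\subsection{Choice of the initial vorticity}

\begin{proposition}\label{fixed}
For each $N$ there are parameters such that $f_{P,n}=\beta_n^\flat(0)$ and, in the variable $x$,
\begin{equation}\label{tuned}
|F_{n,i}-\Theta_{n,i}|\le Ca_n^3\quad\text{for }|x|\le R,
\end{equation}
for all $n\le N$ and all $i$. For these parameters,
\begin{equation}\label{weight}
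|\om|+|\na\om|\le Cd^{10}\ \text{ on }[-\tau_1,0],\qquad|\om^{<n}|+|\na\om^{<n}|\le Cd^{10}\ \text{ on }[0,2\tau_n],
\end{equation}
and on these intervals the two functions are transported by $u$. Finally $\|\om(-\tau_1)\|_{C^{k+1}}\le C$, and $\om(-\tau_1)$ is supported in a compact subset of $\Pi$ independent of $N$.
\end{proposition}

\begin{proof}
Consider the continuous map
$$\xi_{n,i}\mapsto\xi_{n,i}-\mathsf j(F_{n,i})+\mathsf j(\Theta_{n,i}),\qquad f_{P,n}\mapsto\beta_n^\flat(0).$$
By Lemma \ref{stir} and \eqref{flat}, it sends the set of parameters into itself. Schauder's theorem gives a fixed point. There $F_{n,i}$ and $\Theta_{n,i}$ have the same $J$-jet, and \eqref{tuned} follows from $\rho_n^J\le a_n^3$.

For $t\le0$, the $n$-th packet lies in $\mathcal R_n(t)$, and the $n$-th tape lies in $\Re z\ge1+(\tau_n+|t|)/4$. This proves the statement on the support, and shows that the cutoff plays no role. On these pieces $d=r$. As long as their sum has $C^{k+1}$ norm at most one, interior estimates give $|\na^lu|\le Cr^{-l-1/2}$ on them, for $l\le k+1$. The time integral of $|\na u|$ is $o(1)$ on the tapes, and $\na u$ satisfies \eqref{lip} on the packets. Differentiating the transport equation, we obtain by induction on $l\le k+1$
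$$|\na^l\om_{T,n}|\le C\tau_n^{\alpha-3-3l},\qquad|\na^l\om_{P,n}|\preceq a_n.$$
These bounds are $o(1)$, so they hold on $[-\tau_1,0]$.

The same argument gives $|\na\om_{P,j}|\preceq a_j$ on $[0,2\tau_{j+1}]$, when this packet stays in place and away from the others. Together with Lemma \ref{motion}, this proves \eqref{weight} and the remaining assertion.
\end{proof}

We call these solutions the \emph{reference flows}. Let $\om_0\in C^k_c(\Pi)$ be a limit in $C^k$ of $\om(-\tau_1)$ along a sequence $N\to\infty$. Then $\int\om_0=0$, and $\|\om_0\|_{C^k}$ is bounded independently of $\tau_1$.

\section{Passing to the limit}

Let $\om^\e$ solve \eqref{euler} with $\om^\e(-\tau_1)=\om_0$. For $0<\e\le a_n$, let $\beta_n^\e$ be the function transported by $u^\e$ which equals $a_n\beta(x)$ at time $\tau_n$. We define the \emph{output} and the \emph{input} of stage $n$ by
$$\mathcal S_n(\e)=\frac1{\mathcal M_n}\int\beta_n^\e(2\tau_n)\,H(w)-\int\beta\phi,\qquad\mathcal I_n(\e)=\frac\e{\e_n}+\mathcal S_{n+1}(\e).$$
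Both are continuous in $\e>0$, by compactness and uniqueness in the smooth domains $\Pi_\e$.

To estimate them for given $n$ and $\e$, we use a reference flow with $N\ge n+2$ and $\|\om(-\tau_1)-\om_0\|_\infty\le\e^2$. The index $\e=0$ refers to this flow: $u^0=u$, the function $\beta_n^0$ is transported by the truncated velocity, and $\mathcal S_n(0)$ is defined as above.

\subsection{Comparison with the reference flow}

\begin{lemma}\label{crude}
Let $0\le\e\le a_n$. In $\Pi_\e$ we have $|\om^\e(0)-\om(0)|\le C\tau_1\e$, and
$$|u^\e-u^{<n}|\le Ca_nr^{-1/2}\ \text{ on }[0,2\tau_n],\qquad|\beta_n^\e-\beta_n^\flat|\preceq a_n^2\ \text{ on }[0,\tau_n].$$
Moreover $|\beta_n^0-\om_{P,n}|\preceq a_n^2$ at all times.
\end{lemma}

\begin{proof}
Let $\e>0$, and let $g$ be transported by $u^\e$. Then
\begin{equation}\label{diff}
(\pd_t+u^\e\cdot\na)(g-\om^{<n})=-(u^\e-u)\cdot\na\om^{<n}
\end{equation}
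on $[0,2\tau_n]$, and the same holds on $[-\tau_1,0]$ with $\om$ in place of $\om^{<n}$. Take $g=\om^\e$. For $t\le0$, Lemma \ref{BS}(a), (d) and \eqref{weight} bound the right-hand side by $C(\|\om^\e-\om\|_\infty+\e)$. For $t\ge0$ they bound it by $C(\|\om^\e-\om^{<n}\|_\infty+\e+a_n)$. Gronwall's lemma gives the first two estimates, which are obvious when $\e=0$.

The difference $\beta_n^\e-\beta_n^\flat$ vanishes at $\tau_n$. It is transported with the source $-(u^\e-u^{<n})\cdot\na\beta_n^\flat$, which is $\preceq a_n^2$ by \eqref{flat}. The last claim follows since $\om_{P,n}(0)=\beta_n^\flat(0)$.
\end{proof}

Fix $n$ and $0\le\e\le a_n$. Let $X_i$ be the flow map of $u^\e$ over the $i$-th step of the window, in the variable $x$, and write $\Theta_i=\Theta_{n,i}$. By \eqref{tuned} and Lemma \ref{crude},
\begin{equation}\label{step}
|X_i-\Theta_i|\preceq a_n\quad\text{for }|x|\le R.
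\end{equation}
The rotations preserve $|x|$, and all the linear steps together multiply it by at most $4^m$. So particles which start in $|x|\le3$ are in $|x|\le R$ at the end of every step. We denote by $X$ the map over the whole window.

\begin{lemma}\label{exit}
Let $0\le\e\le a_n$. Then
\begin{equation}\label{SX}
\mathcal S_n(\e)=\int\beta\,(\phi\circ X-\phi)+o(1),\qquad|\mathcal S_n(\e)|\le M-1.
\end{equation}
If $n\ge2$, then $\beta_n^\e$ is supported in $|w|\le2\sigma(t)$ for $\tau_n\le t\le2\tau_{n-1}$. In the window $n-1$, for $|w|\le C\ell_{n-1}$,
\begin{equation}\label{field}
\na_w\Psi_\e[\beta_n^\e]=\kappa\e_{n-1}\Bigl(\Bigl(\int\beta\phi+\mathcal S_n(\e)\Bigr)\na_w\Im w+o(1)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Follow a particle of $\beta_n^\e$ from time $\tau_n'$, when $w=\ell_n(W_0+o(1))$, to time $2\tau_{n-1}$, or to $2\tau_1$ if $n=1$. By Lemma \ref{crude} we may replace $u^\e$ by $u^{<n}$ before $2\tau_n$, and by $u^{<n-1}$ afterwards. The errors are $\preceq a_n$ and $\preceq a_{n-1}$, and are negligible below. By \eqref{ode} and \eqref{gap},
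$$\frac{dw}{d\sigma}=\frac{\overline{w^2+\mathsf e(w)}}{|w|^2},$$
where $\mathsf e$ is holomorphic for $|w|\le4\sigma$ and real on the real axis. It is $O(\sigma^2t^\gamma)$ outside the window $n-1$, and $O(\sigma^2t^{2\delta})$ inside it.

Write $\theta=\arg w$. When $\mathsf e=0$ we have $d|w|/d\sigma=\cos3\theta$ and $|w|\,d\theta/d\sigma=-\sin3\theta$, and $H$ is conserved. As long as $|w|$ is comparable to $\ell_n+\sigma-\sigma(\tau_n')$, the relative error $|\mathsf e|/|w|^2$ is $O(t^{\delta/2})$. So the particle enters the sector $\theta<\pi/12$ after a bounded interval of $s$, stays there, and $|w|$ remains comparable to this quantity and at most $2\sigma$. Along the whole trajectory $H$ is comparable to $|w|^2\Im w$. Cauchy's estimate for $\Im\mathsf e$ gives
$$\Bigl|\frac{d\log H}{d\sigma}\Bigr|=\frac{|\Im(w^2\bar{\mathsf e})|}{|w|^2H}\le\frac{C\sup|\mathsf e|}{|w|^3}.$$
The integral of this bound is $O(t^{\delta/2})=o(\rho_n)$. Thus $H$ is conserved up to a factor $1+o(\rho_n)$. In particular $d\ge c\ell_n^3$, so the cutoff plays no role when $\e=0$. Now \eqref{SX} follows from \eqref{Hlab} and $\int\beta=0$.

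Since $\sin3\theta=3H/|w|^3$, integration of the equation for $|w|$ gives $w=\sigma_{n-1}(1+o(\rho_n))$ in the window $n-1$. For a source $w'$ at such a position and $|w|\le C\ell_{n-1}$, formula \eqref{green} yields
$$\na_wG_0=\frac{H(w')}{\pi\sigma_{n-1}^4}\bigl(\na_w\Im w+o(\rho_n)\bigr).$$
By Lemma \ref{BS}(d), replacing $\Psi$ by $\Psi_\e$ makes an error $\preceq\e a_n$. The definition of $\e_{n-1}$ gives \eqref{field}.
\end{proof}

\subsection{From one stage to the next}

\begin{proposition}\label{transfer}
For the reference flows, $\mathcal S_n(0)=o(1)$. For $0<\e\le M\e_n$,
$$\bigl|\mathcal S_n(\e)-\mathcal F_n(\mathcal G\,\mathcal I_n(\e))\bigr|\le\eta/2+o(1).$$
\end{proposition}

\begin{proof}
Let $0\le\e\le M\e_n$, and write $L=L_n=\Lambda^m$. Let $X^i$ and $\Theta^i$ be the compositions of the first $i$ true and programmed steps, and let $Y^i=(\Theta^i)^{-1}\circ X^i$. Give a step the \emph{level} $l_i=\Lambda^j$ if it belongs to $\mathsf D\mathsf R_j$ or to its inverse, and the level $L$ if it is a waiting step. On bounded sets, $(\Theta^i)^{\pm1}$ has Lipschitz constant at most $Cl_i$. Since the program retraces its steps, $\Theta^i\circ(\Theta^{i'})^{-1}$ has Lipschitz constant at most $C\Lambda\max(l_i/l_{i'},l_{i'}/l_i)$. In particular, on $|x|\le3$,
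\begin{equation}\label{Y}
|Y^i-Y^{i-1}|\le Cl_i\sup_{|x|\le R}|X_i-\Theta_i|.
\end{equation}

\emph{Step 1: the velocity induced by the $n$-th packet.} Let $i_0$ be the first step of level at least $L^{1/2}$, and let $t^*$ be the end of the last such step. By \eqref{step} and \eqref{Y}, $|Y^i-\mathrm{id}|\preceq a_nL^{1/2}$ for $i\le i_0$. For the later steps up to $t^*$, we propagate each error forward by the programmed maps, and obtain
$$|X^i-\Theta^i\circ Y^{i_0}|\preceq a_nL^{1/2}.$$
The maps $Y^i$ preserve area and $\beta$ is Lipschitz. Hence, for all steps up to $t^*$,
$$\|\beta\circ(X^i)^{-1}-\beta\circ(\Theta^i)^{-1}\|_{-1}\preceq a_nL^{1/2}\le a_n^{0.49}.$$
Within a step, the true flow is at distance $\preceq a_n$ from that of $U_n$, which has Lipschitz constant $\preceq1$. So $\|\beta_n^\e-\beta_n^0\|_{-1}\preceq a_n^{1.49}$ on $[\tau_n,t^*]$. Recall that $a_{n+2}=a_n^{1.002001}$. Lemma \ref{BS}(a), (d) and Lemma \ref{crude} give
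\begin{equation}\label{self1}
|K_\e[\beta_n^\e]-K[\beta_n^0]|\le a_{n+2}r^{-1/2}\quad\text{on }[0,t^*].
\end{equation}
Call a step \emph{high} if $l_i\ge L^{31/32}$. During a high step, Lemma \ref{echo}(a) gives $\|\beta_n^\e\|_{-1}\preceq a_nL^{-1/32}$. By Lemma \ref{BS}(a), $r^{1/2}|K_\e[\beta_n^\e]|\preceq a_nL^{-1/96}$, and so
\begin{equation}\label{self2}
|K_\e[\beta_n^\e]|\le a_{n+2}r^{-1/2}\quad\text{during the high steps}.
\end{equation}
The sum of \eqref{Y} over all the other steps is $\preceq a_nL^{31/32}$, which is $o(1)$.

\emph{Step 2: the reference flow.} By Lemma \ref{crude} and the proof of Lemma \ref{exit}, the cutoff in $U_n$ removes from the packet $n+1$ only a part of size $\preceq a_{n+1}^2$. With \eqref{self2}, this gives
\begin{equation}\label{uU}
|u-U_n|\le Ca_{n+2}r^{-1/2}\quad\text{during the high steps}.
\end{equation}
For $\e=0$, the sum of \eqref{Y} over the high steps is then $\preceq a_{n+2}L$, which is $o(1)$. Thus $X=\mathrm{id}+o(1)$ and $\mathcal S_n(0)=o(1)$. This holds for every $n\le N$.

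\emph{Step 3: the rest of the vorticity.} Let $\e>0$ and $g=\om^\e-\beta_n^\e-\beta_{n+1}^\e$. By Lemma \ref{crude},
$$\|g-\om^{<n}\|_\infty\le C\tau_1\e+Ca_{n+2}=o(\e_n)\quad\text{at }t=0.$$
By \eqref{self1}, we have on $[0,t^*]$
\begin{equation}\label{dec}
\begin{aligned}
u^\e-u={}&K_\e[g-\om^{<n}]+(K_\e-K)[\om^{<n}]\\
&+K_\e[\beta^\e_{n+1}]-K[\beta^0_{n+1}]+O(a_{n+2}r^{-1/2}).
\end{aligned}
\end{equation}
Up to errors $\preceq a_{n+1}^2$, the functions $\beta^\e_{n+1}$ and $\beta^0_{n+1}$ are supported in $|w|\le C\sigma_n$. By \eqref{gap} and Lemma \ref{BS}(a), on $\supp\om^{<n}$ they induce velocities at most
$$Cr^{-3/2}\bigl(a_{n+1}\ell_{n+1}^4\rho_{n+1}^2+a_{n+2}\bigr)=o(\e_n)\,r^{-3/2}.$$
Here we used $\sigma_n^4=o(\ell_{n+1}^3\rho_{n+1})$. Insert \eqref{dec} in \eqref{diff}, and use \eqref{weight} and $t^*=o(1)$. Gronwall's lemma gives $\|g-\om^{<n}\|_\infty=o(\e_n)$ on $[0,t^*]$.

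\emph{Step 4: the displacement.} We evaluate \eqref{dec} for $|w|\le C\ell_n$ during the high steps. The first term is controlled by Step 3. For the second we use Lemma \ref{BS}(d). Here $c_*[\om^{<n}]=\kappa+o(1)$, since the background has moved by $o(1)$ and the other pieces are $o(1)$. For the next two we use \eqref{field} and $\mathcal S_{n+1}(0)=o(1)$. With \eqref{uU}, the stream function of $u^\e-U_n$ therefore has $w$-gradient
$$\kappa\e_n\bigl(\mathcal I_n(\e)\na_w\Im w+o(1)\bigr),\qquad|\mathcal I_n(\e)|\le2M.$$
By \eqref{Ln}, this amounts to adding $\lambda^3E$ to the numerator of \eqref{model}, with
$$E=\frac{\rho_n\mathcal G}{LI_n}\bigl(\mathcal I_n(\e)+o(1)\bigr).$$
Hence $|X_i-\Theta_i|\le C/(LI_n)$ for every high step. Only $O(\rho_n^{-4})=o(I_n)$ steps are not waiting steps, so their total contribution to \eqref{Y} is $o(1)$.

Put $y=\mathcal G\mathcal I_n(\e)$. By \eqref{tuned} and the last assertion of Lemma \ref{stir}, each waiting step moves every point of $|x|\le R$ by $(y,0)/(LI_n)$, up to an error $(\eta'|y|+o(1))/(LI_n)$. Together they translate by $(y/L,0)$, up to $(\eta'|y|+o(1))/L$.

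Let $Y$ be the map $Y^i$ at the start of the waiting steps. It preserves area and equals $\mathrm{id}+o(1)$. We have shown that
$$|X-Y_y\circ Y|\le C_m\eta'|y|+o(1),$$
where $C_m$ depends only on $m$. Insert this in \eqref{SX} and change variables by $Y$. We obtain $|\mathcal S_n(\e)-\mathcal F_n(y)|\le C_m'\mathcal GM\eta'+o(1)$. It remains to require, in Subsection \ref{scales}, that $C_m'\mathcal GM\eta'\le\eta/2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $\tau_1$ small. By Proposition \ref{transfer}, Lemma \ref{echo}(b) and \eqref{const}, for all $n$ and $0<\e\le M\e_n$,
\begin{equation}\label{law}
\mathcal S_n\le\eta,\qquad|\mathcal I_n|=2\eta\ \Rightarrow\ \mathcal S_n\ge-\tfrac32\eta,\qquad|\mathcal I_n|=\mu\ \Rightarrow\ \mathcal S_n\le-\tfrac32\mu.
\end{equation}
Fix any $n_0$, and let $\e$ range over the interval $[\e_{n_0+1},M\e_{n_0}]$. We claim that, for every $n\le n_0$, the function $|\mathcal I_n|$ takes both values $2\eta$ and $\mu$ on this interval.

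At the left endpoint, \eqref{law} for the index $n_0+1$ gives $\mathcal I_{n_0}\le\eta+o(1)$. At the right endpoint, \eqref{SX} gives $\mathcal I_{n_0}\ge1$. So the claim holds for $n_0$, by continuity. Suppose that it holds for some $n\ge2$. By \eqref{law}, $\mathcal S_n$ takes a value at least $-\frac32\eta$ and a value at most $-\frac32\mu$. Since $\mathcal I_{n-1}=\mathcal S_n+o(1)$ on the interval, $\mathcal I_{n-1}$ takes the values $-2\eta$ and $-\mu$. This proves the claim. As $n_0$ is arbitrary,
$$\liminf_{\e\to0}\mathcal S_1(\e)\le-\tfrac32\mu,\qquad\limsup_{\e\to0}\mathcal S_1(\e)\ge-\tfrac32\eta\ge-\tfrac38\mu.$$

By Lemma \ref{crude}, for $\e\le a_2$ we have $\om^\e-\beta_1^\e=O(a_2)$ at time $0$, in a fixed neighborhood of the origin. This difference is transported, and particles move by $o(1)$. So the same bound holds at time $2\tau_1$ in a smaller fixed neighborhood. Let $\varphi$ be $H(w)/\mathcal M_1$ times a fixed cutoff, supported in this neighborhood and equal to one near $0$. Since $H$ vanishes on both sides of $\Gamma$, we have $\varphi\in C_c(\R^2)$, and
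$$\int\om^\e(2\tau_1)\,\varphi=\int\beta\phi+\mathcal S_1(\e)+o(1).$$
The lower and upper limits of this integral as $\e\to0$ differ by at least $\mu$.

Now replace $\om^\e(t)$ by $3\tau_1\om^\e(3\tau_1t-\tau_1)$. This is again a solution of \eqref{euler}. Its initial vorticity $3\tau_1\om_0$ has $C^k$ norm $O(\tau_1)$, and (a) holds. The integral in (a) is continuous in $\e$, so every number between its lower and upper limits is its limit along some sequence $\e\to0$. The compactness theorem of \cite{La}, recalled in the introduction, applies to this sequence and gives (b). \qed

\section*{List of notations}

\subsection*{Domains and coordinates}\

$\Gamma$, $\Pi$, $\Omega_\e$, $\Pi_\e$: the plate, its exterior, the ellipse, its exterior.

$\zeta$, $T$, $w$: conformal coordinates; $d$, $r$: distances to $\Gamma$ and to its endpoints (Section 2).

$W$, $s$, $(Q,P)$, $x$: rescaled variables of a stage; $[\tau_n,\tau_n']$: its window (Section 4).

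\subsection*{Functions}\

$\Psi_\e$, $K_\e$: stream function and velocity operators; $c_j$, $\tilde c_j$, $c_*$: coefficients at the endpoints.

$\beta$, $\phi$, $\Phi_n$, $\mathcal F_n$: packet profile, observable, mixing map, response (Lemma \ref{echo}).

$\om_B$, $\om_{T,n}$, $\om_{P,n}$: background, tapes, packets; $\om^{<n}$, $U_n$, $\beta_n^\flat$: see Subsection \ref{origin}.

$\mathcal I_n$, $\mathcal S_n$: input and output of stage $n$ (Section 6).

\begin{thebibliography}{99}

\bibitem{AN} Agrawal S. and Nahmod A.R., {\it Uniqueness of the 2D Euler equation on rough domains}, arXiv:2308.12926.

\bibitem{BCG} Blumenthal A., Coti Zelati M. and Gvalani R.S., {\it Exponential mixing for random dynamical systems and an example of Pierrehumbert}, Ann. Probab. 51 (2023).

\bibitem{Ch} Choi H., {\it Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

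\bibitem{Co} Coiculescu M.P., {\it Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$}, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{DT} Di Plinio F. and Temam R., {\it Grisvard's shift theorem near $L^\infty$ and Yudovich theory on polygonal domains}, SIAM J. Math. Anal. 47 (2015).

\bibitem{GL} G\'erard-Varet D. and Lacave C., {\it The two-dimensional Euler equations on singular domains}, Arch. Ration. Mech. Anal. 209 (2013).

\bibitem{HZ} Han Z. and Zlato\v s A., {\it Euler equations on general planar domains}, Ann. PDE 7 (2021).

\bibitem{HQSZ} Hou T.Y., Qin X., Song P. and Zhang W., {\it Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{HT} Huysmans L. and Titi E.S., {\it Non-uniqueness and inadmissibility of the vanishing viscosity limit of the passive scalar transport equation}, arXiv:2307.00809.

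\bibitem{ILL} Iftimie D., Lopes Filho M.C. and Nussenzveig Lopes H.J., {\it Two dimensional incompressible ideal flow around a small obstacle}, Comm. Partial Differential Equations 28 (2003), 349--379.

\bibitem{Ju} Jurdjevic V., {\it Geometric Control Theory}, Cambridge University Press, 1997.

\bibitem{Ki} Kikuchi K., {\it Exterior problem for the two-dimensional Euler equation}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 30 (1983), 63--92.

\bibitem{KZ} Kiselev A. and Zlato\v s A., {\it Blow up for the 2D Euler equation on some bounded domains}, J. Differential Equations 259 (2015), 3490--3494.

\bibitem{La} Lacave C., {\it Two dimensional incompressible ideal flow around a thin obstacle tending to a curve}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009); arXiv:0804.2879.

\bibitem{La2} Lacave C., {\it Uniqueness for two-dimensional incompressible ideal flow on singular domains}, SIAM J. Math. Anal. 47 (2015).

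\bibitem{LMW} Lacave C., Miot E. and Wang C., {\it Uniqueness for the two-dimensional Euler equations on domains with corners}, Indiana Univ. Math. J. 63 (2014).

\bibitem{LZ} Lacave C. and Zlato\v s A., {\it The Euler equations in planar domains with corners}, Arch. Ration. Mech. Anal. 234 (2019).

\bibitem{Vi} Vishik M., {\it Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid}, Parts I and II, preprints, 2018.

\bibitem{Yu} Yudovich V.I., {\it Non-stationary flow of an ideal incompressible liquid}, USSR Comput. Math. Math. Phys. 3 (1963).

\end{thebibliography}
\end{document}
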